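\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{application}[theorem]{Application}
\numberwithin{equation}{section}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\FF{{\mathbb F}}
\newcommand\DD{{\mathbb D}}
\newcommand\PP{{\mathbb P}}
\newcommand\CA{{\mathcal A}}
\newcommand\CM{{\mathcal M}}
\newcommand\CO{{\mathcal O}}
\newcommand\CT{{\mathcal T}}
\newcommand\CY{{\mathcal Y}}
\newcommand\CZ{{\mathcal Z}}
\newcommand\tr{{\mathsf T}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\diag}{diag}

\title[Newton polygons on the Torelli locus]{Newton polygons of codimension up to $3g-o(g)$ on the Torelli locus in every characteristic}
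\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which Newton polygon strata of $\CA_g$ contain the Jacobian of a smooth curve. Counting dimensions suggests that a stratum does so when its codimension is at most $3g-3$. We prove this up to an error of lower order, uniformly in the characteristic: there is an absolute constant $C$ such that, for every prime $p$, every symmetric Newton polygon of codimension at most $3g-Cg^{5/6}$ occurs on $\CM_g$, along a component of the expected dimension. There is no condition on the slopes or the $p$-rank.

As an application, for large $g$ and every $p$, we realize all the Newton polygons with slopes $d/g$ and $1-d/g$, $\gcd(d,g)=1$, that the dimension count allows. We also obtain Oort's conjecture on amalgamate sums in the same range of codimensions.

MSC classifications: primary 11G20, 14H10, 14H40; secondary 14G17, 14K10, 14L05.
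\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Fix a prime $p$, and let $\CA_g$ and $\CM_g$ be the moduli spaces of principally polarized abelian varieties of dimension $g$ and of smooth curves of genus $g$ over $\overline{\FF}_p$. Each symmetric Newton polygon $\nu$ of height $2g$ defines a non-empty stratum $\CA_g[\nu]$, whose codimension we denote by $\cd(\nu)$. We say that $\nu$ \emph{occurs on} $\CM_g$ if the preimage $\CM_g[\nu]$ of this stratum under the Torelli morphism is non-empty.

The basic problem is to decide which $\nu$ occur. Dimensions make this likely when $\cd(\nu)\le 3g-3$. Even then it is hard to produce smooth curves, since reducible curves can meet $\CA_g[\nu]$ in loci of excess dimension. In this paper, we show that these likely intersections do occur, in every characteristic, up to an error of lower order in the codimension.

\begin{theorem}\label{main}
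There is an absolute constant $C$ with the following property. Let $p$ be any prime, and let $\nu$ be a symmetric Newton polygon of height $2g$ with
\[\cd(\nu)\le 3g-Cg^{5/6}.\]
Then there is a smooth curve of genus $g$ over $\overline{\FF}_p$ with Newton polygon $\nu$. Moreover, $\CM_g[\nu]$ has an irreducible component of codimension $\cd(\nu)$ in $\CM_g$.
\end{theorem}

The coefficient $3$ cannot be increased, because $\dim\CM_g=3g-3$. We do not compute $C$. The polygons with $3g-Cg^{5/6}<\cd(\nu)\le 3g-3$ are not covered, and we do not show that any polygon fails to occur.

\subsection{Comparison with earlier results}

Much of the work on this problem is guided by the following conjecture.

\begin{conjecture}[{\cite[Conjecture 8.5.7]{O05}}]\label{oort}
If $\nu_1$ occurs on $\CM_{g_1}$ and $\nu_2$ occurs on $\CM_{g_2}$, then the amalgamate sum $\nu_1\oplus\nu_2$ occurs on $\CM_{g_1+g_2}$.
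\end{conjecture}

Faber and van der Geer \cite{FvdG} proved that every $p$-rank occurs. Pries showed that slopes $0$ and $1$ can be added to a polygon which occurs with the expected codimension \cite[Theorem 6.4]{P18}, and that every polygon of $p$-rank at least $g-4$ occurs for every $p$ \cite{P23}. Supersingular curves exist for every $p$ in genus $4$ \cite{KHS} and, by recent work of Ray (see the introduction of \cite{G5}), in genus $5$ and $6$. The polygons exhibited in these results have bounded codimension. See \cite{P25} for a survey.

Polygons of large codimension have been obtained from covers of curves. Examples are the supersingular curves of van der Geer and van der Vlugt for $p=2$ \cite{vv}, and the cyclic covers of $\PP^1$ constructed by Li, Mantovan, Pries, and Tang \cite{LMPT}, whose paper is our starting point. Blache \cite{Bl} has since shown that a generic tame abelian cover of $\PP^1$ is $\mu$-ordinary. These methods reach unlikely intersections, but the available slopes are constrained by the group action and by $p$. For $p$ large with respect to $g$, Urbanik and Yang \cite{UY} study the analogous dimension threshold for split Jacobians.

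We share with \cite{FvdG,P18,LMPT} the idea of deforming a reducible curve. There, the reducible curve already has the desired invariants. Here we always start from a rational curve with $g$ supersingular elliptic tails, and the polygon $\nu$ appears only after deforming. This lets us reach indecomposable polygons. We use the displays of Norman \cite{No}, a variant of Oort's Cayley--Hamilton method \cite{O00}, and the asymptotic period relations of Poincar\'e and Fay \cite{Fay}.

\subsection{Outline of main results}

Section \ref{Sprelim} contains background. In Section \ref{Stails}, we compute the leading terms of the equations of the Newton strata near the curve with $g$ tails. This reduces Theorem \ref{main} to finding a solution of an explicit system of equations at which the solution set has the expected dimension (Propositions \ref{criterion} and \ref{modes}).

In Section \ref{Sdata}, we divide all but $O(g^{5/6})$ of the tails into blocks of size $m\approx g^{1/6}$, and assign about $3m$ equations to each block. In Section \ref{Sbase}, we solve a model of these equations, using an orthogonal basis of $\FF_{p^m}$. In Section \ref{Sproof}, we show that the true system degenerates to this model. The remaining tails are used to direct each block to its equations. When the $p$-rank is small, they must also be prevented from contributing slopes $0$ and $1$; this is done in Section \ref{Sfinal}.

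\subsection{Applications}

The following consequences are proved in Section \ref{Sapp}. For $d<g/2$ prime to $g$, let $(d/g,(g-d)/g)$ be the polygon having these two slopes with multiplicity $g$.

\begin{application}\label{app1}
There is an absolute constant $g_0$ such that, for $g\ge g_0$ and every $p$, every symmetric Newton polygon of height $2g$ whose $g$ smallest slopes have sum at most $4$ occurs on $\CM_g$. In particular, every polygon $(d/g,(g-d)/g)$ of codimension at most $3g-3$ occurs.
\end{application}

\begin{application}\label{app2}
There is an absolute constant $C'$ such that, for every $p$ and every symmetric Newton polygon $\nu$ of height $2g$ with $\cd(\nu)\le 3g$, the polygon $\nu\oplus(0,1)^e$ occurs on $\CM_{g+e}$ for all $e\ge C'g^{5/6}$. Also, Conjecture \ref{oort} holds whenever $\nu_1\oplus\nu_2$ satisfies the bound in Theorem \ref{main}.
\end{application}

\section{Notations and Preliminaries}\label{Sprelim}

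\subsection{Frobenius twists}

Let $\FF=\overline{\FF}_p$. For $i\in\ZZ$, put $[i]=p^{-i}$. Exponents $[i]$ act entrywise on vectors and matrices.

A vector is \emph{independent} if its coordinates are linearly independent over $\FF_p$. By Moore's determinant formula \cite[\S1.3]{Go}, if the coordinates of $\eta$ span an $\FF_p$-space of dimension $a$, then any $a$ consecutive twists $\eta^{[i]}$ form a basis of the span of all the twists.

\begin{lemma}\label{dual}
Let $\eta\in\FF^m$ be independent. Define $\eta^*$ by $\eta^*\cdot\eta=1$ and $\eta^*\cdot\eta^{[i]}=0$ for $0<i<m$. Then $\eta^*$ is independent and $\eta^*\cdot\eta^{[m]}\ne0$. The vectors orthogonal to $\eta^{[i]}$ for all $a<i<a+m$ are the multiples of $(\eta^*)^{[a]}$.
\end{lemma}

\begin{proof}
The twists $(\eta^*)^{[-i]}$ with $0<i<m$ are orthogonal to $\eta$, so their span does not contain $\eta^*$. Hence $\eta^*$ is independent. The rest holds because any $m$ consecutive twists of $\eta$ form a basis.
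\end{proof}

\subsection{Newton polygons}

We view a symmetric Newton polygon $\nu$ of height $2g$ as a convex function on $[0,2g]$. By \cite[Theorem 4.1]{O01}, $\cd(\nu)=\sum_{x=1}^g\lceil\nu(x)\rceil$.

\begin{notation}
Let $r=\lfloor\nu(g)\rfloor$. For $0\le j\le r$, put
\[r_j=\#\{x\in\{1,\dots,g\}\mid \nu(x)>j\},\qquad R_j=\min(j+r_j,g-1).\]
Define two sets of pairs of integers, with $0\le j\le r$ in both:
\[\Lambda=\{(i,j)\mid j\le i<j+r_j\}\ \subset\ \Lambda^+=\{(i,j)\mid j\le i\le R_j\}.\]
We call $j$ the \emph{row} of $(i,j)$.
\end{notation}

Thus $\#\Lambda=\sum r_j=\cd(\nu)$. The slopes of $\nu$ on $[0,g]$ are at most $1/2$, so $r_j>r_{j+1}$. Hence $R_j$ is non-increasing and $r^2\le2\cd(\nu)$.

\subsection{Dieudonn\'e modules with one generator}

Let $K\supset\FF$ be algebraically closed, let $v$ be the valuation of $W(K)$, and let $\DD=W(K)[[F,V]]$ be the completed Dieudonn\'e ring. It is a local ring, with an anti-involution that fixes $W(K)$ and exchanges $F$ and $V$. The next lemma is a form of \cite[Proposition 2.7]{O00}.

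\begin{lemma}\label{cyclic}
Let $X/K$ be a principally polarized abelian variety of dimension $g$ with Newton polygon $\nu'$. Suppose that the local-local part of its Dieudonn\'e module is $\DD/\DD\ell$, where
\[\ell=a_0+\sum_{s\ge1}(a_sF^s+V^sa_s).\]
Then $\nu'$ lies on or above $\nu$ if and only if $v(a_s)\ge\nu(g-s)$ for $0\le s<g$. If, in addition, equality holds whenever $g-s$ is a break point of $\nu$, then $\nu'=\nu$.
\end{lemma}

\begin{proof}
Let $M=\DD/\DD\ell$ have rank $2h$ and generator $x$. The case $h=0$ is immediate. Since $\dim M/VM=h$, the first unit among the $a_s$ is $a_h$. The relations $\ell x=F\ell x=V\ell x=0$ show that $F^hx,\dots,Fx,x,Vx,\dots,V^{h-1}x$ span $M/pM$, so they form a basis of $M$.

Expressing $V^hx$ in this basis gives a relation $\Psi=u\ell$. Reducing modulo $F$ shows that $u$ is a unit, and reducing modulo $V$ then shows that the coefficient of $F^h$ in $\Psi$ is a unit. So $F^h\Psi$ is a polynomial in $F$ of degree $2h$ which kills the cyclic vector $x$ of $M[1/p]$. Its Newton polygon is that of $M$, by \cite[p.~82, Lemma 2]{De}.

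For $0<\lambda\le1/2$, let $v_\lambda(\sum_{s\in\ZZ}b_sF^s)=\min_s(v(b_s)+s\lambda)$, where $V=pF^{-1}$. On $\DD$ we have $v_\lambda\ge0$ and $v_\lambda(yy')\ge v_\lambda(y)+v_\lambda(y')$. Hence $v_\lambda(\ell)=v_\lambda(\Psi)$, that is,
\[\min_{s\ge0}\big(v(a_s)+s\lambda\big)=\min_{0\le s\le g}\big(\nu'(g-s)+s\lambda\big).\]
The slopes of $\nu$ and $\nu'$ on $[0,g]$ lie in $[0,1/2]$, so this gives the first claim. In particular $v(a_s)\ge\nu'(g-s)$. Under the additional hypothesis, $\nu'$ and $\nu$ therefore agree at the break points of $\nu$, and so they are equal.
\end{proof}

\subsection{Proper solutions}\label{Sproper}

Varieties are equidimensional and defined over $\FF$. A \emph{function} is a $p$-power root of a regular function.

\begin{definition}
A solution $x$ of a system $f_1=\dots=f_a=0$ is \emph{proper} if the solution set has codimension $a$ at $x$.
\end{definition}

\begin{lemma}\label{krull}
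Let $x$ be a proper solution of $f_1=\dots=f_a=f'_1=\dots=f'_b=0$. Every neighborhood of $x$ contains a proper solution of $f_1=\dots=f_a=0$ at which no $f'_j$ vanishes.
\end{lemma}

\begin{proof}
By Krull's theorem, each component of $\{f_1=\dots=f_a=0\}$ through $x$ has codimension $a$, and no $f'_j$ vanishes identically on it.
\end{proof}

So, when looking for a proper solution, we may add equations and unknowns. We may eliminate unknowns which are uniquely determined by equally many equations. We may also \emph{pass to a limit}, as follows.

Introduce a new unknown $t$ and rescale some unknowns, written $x\mapsto t^ax$ with $a\in\ZZ[1/p]$. Multiply the equations by powers of $t$ so that they extend across $t=0$. Setting $t=0$ gives the \emph{limit system}. By Lemma \ref{krull} with $f'_1=t$, every neighborhood of a proper solution of the limit system contains proper solutions with $t\neq0$, and these give proper solutions of the original system.

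We write $o(1)$ for a function vanishing along $t=0$ near the chosen solution. If $f$ is non-zero at that solution, we may assume that any given function $t^a(f+o(1))$ is non-zero at the new one.

\section{Deforming a rational curve with supersingular tails}\label{Stails}

In this section, we reduce Theorem \ref{main} to an explicit system of equations. Let $g\ge3$ and $n=g-1$.

\subsection{The period matrix}

Let $E_0$ be a supersingular elliptic curve, with display $FX=Y$, $Y=-VX$. By \cite{No} and \cite[(1.12)--(1.15)]{O00}, the universal principally polarized deformation of $E_0^g$ has coordinates $t_{kl}=t_{lk}$ for $0\le k,l\le n$. At a geometric point, its Dieudonn\'e module has generators $X_0,\dots,X_n$ and relations
\begin{equation}\label{display}
(F+V)X_k=\sum_l\underline{t_{kl}}\,X_l,
\end{equation}
where an underline denotes the Teichm\"uller lift.

Attach a copy of $E_0$ to $\PP^1$ at $z_0=\infty$ and at distinct points $z_1,\dots,z_n$. Consider a formally smooth chart $\operatorname{Spec}\CO_0\to\overline{\CM}_g$ at this stable curve whose coordinates are the positions $z_1,\dots,z_n$, the smoothing parameters $s_0,\dots,s_n$ of the nodes, and the moduli of the tails. For the latter we may take the functions $t_{kk}$. Give $z_k$, $s_k$, $t_{kk}$ the weights $0$, $1$, $2$.

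\begin{lemma}\label{periods}
For a suitable normalization of the $s_k$, and for distinct $k,l\ge1$,
\[t_{0l}\equiv s_0s_l,\qquad t_{kl}\equiv\frac{s_ks_l}{(z_k-z_l)^2}\]
modulo terms of weight at least $3$.
\end{lemma}

\begin{proof}
Work first over $\ZZ$. Let $I$ be the ideal of the locus of products of elliptic curves in $\CA_g$, and let $I'$ be the ideal of the stratum of rational curves with $g$ elliptic tails. The Kodaira--Spencer map identifies $I/I^2$ with $\bigoplus_{k<l}\omega_k\otimes\omega_l$, where $\omega_k$ is the Hodge bundle of the $k$-th factor. Also $I'/I'^2=\bigoplus_k\omega_k\otimes T^*_{z_k}\PP^1$.

Over $\mathbb C$, the pullback of $I$ lies in $I'^2$, and the induced map $\omega_k\otimes\omega_l\to I'^2/I'^3$ is multiplication by $\pm dz_k\,dz_l/(z_k-z_l)^2$. This is the asymptotic period relation of \cite[p.~45]{Fay}; for this normalization see \cite[Proposition 3.4]{HN} and \cite[\S2.3]{Dr}. The infinitesimal neighborhoods of the stratum are flat over $\ZZ$. So both statements hold over $\ZZ$, and hence modulo $p$.

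The $t_{kl}$ with $k\ne l$ generate $I$. At $E_0^g$ they correspond, up to a common non-zero constant, to the products of the invariant differentials of the factors. We absorb this constant in the $s_k$.
\end{proof}

\subsection{The leading terms of the Newton strata}

\begin{definition}
Let $\CT$ be the variety of triples $(b,d,z)$ of vectors of length $n$ such that the $b_k$ are non-zero, the $z_k$ are distinct, and the symmetric matrix $T$ with
\[T_{kk}=d_k,\qquad T_{kl}=b_kb_l/(z_k-z_l)^2\quad(k\ne l)\]
is invertible. Put
\[w_0=T^{-1}b,\qquad w_{i+1}=T^{-1}w_i^{[1]},\qquad c_{ij}=w_i^\tr Tw_j.\]
\emph{System} (S) consists of the equations $c_{ij}=0$ for $(i,j)\in\Lambda^+\setminus\{(0,0),(1,0)\}$.
\end{definition}

\begin{proposition}\label{criterion}
If {\rm(S)} has a proper solution on $\CT$ with $c_{10}\ne0$, then $\CM_g[\nu]$ is non-empty and has a component of codimension $\cd(\nu)$.
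\end{proposition}

\begin{proof}
Scaling $(b,z)$ by $\lambda$ multiplies $c_{ij}$ by $\lambda^{[i]+[j]}$. So (S), together with $c_{10}=-1$ and $d_0=c_{00}$ for a new unknown $d_0$, has a proper solution.

Substitute $s_0=t$, $s_k=tb_k$ for $k\ge1$, and $t_{kk}=t^2d_k$ for $k\ge0$. Let $\CO$ be the completion of $\CO_0[b,d_0,d]$ at $t=0$ and the chosen solution. It is a power series ring with coordinates $t,b,d_0,d,z$, and $\operatorname{Spec}\CO[1/t]$ is flat over $\CM_g$. Put $\tau=t^2$. By Lemma \ref{periods},
\[(t_{kl})=\tau\begin{pmatrix}d_0&b'^\tr\\ b'&T'\end{pmatrix},\qquad b'\equiv b,\quad T'\equiv T\pmod t.\]

At a geometric point with $t\ne0$, the matrix $\underline{\tau T'}-(F+V)$ is invertible over $\DD$. Eliminating $X_1,\dots,X_n$ from \eqref{display} shows that the local-local part of the Dieudonn\'e module is $\DD/\DD\ell$, where
\[\ell=\underline{\tau d_0}-(F+V)-\underline{\tau b'}^{\,\tr}\big(\underline{\tau T'}-(F+V)\big)^{-1}\underline{\tau b'}.\]
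This element is fixed by the anti-involution, so it has the form required in Lemma \ref{cyclic}.

Expand the inverse as a geometric series, and move the letters $F$ and $V$ to the right. A word with $i$ letters $F$ and $j\le i$ letters $V$ contributes $p^j\underline{\tau}^{-\mu}$ times an element of $W(\CO^{\rm perf})$ to $a_{i-j}$. For the empty word, $\mu=-1$. Otherwise $\mu$ is the sum of $p^{\#F-\#V}$ over the non-empty proper initial segments of the word. For given $(i,j)$, the maximum $\mu(i,j)$ is attained only by $F^iV^j$, and $\mu(i+1,j+1)>\mu(i,j)$.

It follows that $\underline{\tau}^{\mu(i,j)}a_{i-j}$ modulo $p^{j+1}$ lies in $W_{j+1}(\CO^{\rm perf})$. Let $f_{ij}$ be its last Witt coordinate. Among the words, only $F^iV^j$ contributes to $f_{ij}$ along $t=0$. With $S=T^{-1}$, its coefficient is
\[-b^\tr S\,S^{[-1]}\cdots S^{[-i]}\cdots S^{[j-i]}\,b^{[j-i]}=-c_{ij}^{p^i}.\]
So, up to sign and $p$-th powers, $f_{ij}$ restricts to $c_{ij}$ on $t=0$. The two exceptions are $f_{00}$ and $f_{10}$, which restrict to $d_0-c_{00}$ and $1+c_{10}$.

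Therefore $t$ and the $f_{ij}$ with $(i,j)\in\Lambda^+$ form part of a system of parameters. Let $\mathfrak p$ be a generic point of the locus where $f_{ij}=0$ for all $(i,j)\in\Lambda$. It has codimension $\cd(\nu)$. Neither $t$ nor any $f_{ij}$ with $(i,j)\in\Lambda^+\setminus\Lambda$ vanishes at $\mathfrak p$.

For $t\neq0$, the equations indexed by $\Lambda$ say that $v(a_s)\ge\nu(g-s)$ for $0\le s<g$. A break point $g-s$ of $\nu$ with $0\le s<g$ and height $j$ has $s=r_j$, and corresponds to $(j+r_j,j)\in\Lambda^+\setminus\Lambda$. By Lemma \ref{cyclic}, the curve at $\mathfrak p$ has Newton polygon $\nu$, and $\mathfrak p$ is a generic point of the preimage of $\CM_g[\nu]$. Flatness gives the claim about the codimension.
\end{proof}

\subsection{Diagonalizing Frobenius}

We now change coordinates by means of a Lang covering. We call the indices $1,\dots,n$ \emph{tails}. Fix a partition of them into subsets, called \emph{clusters}.

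\begin{definition}
Let $\CY$ be the variety of tuples $(e,h,z,D)$ of the following kind. The vectors $e,h$ have non-zero coordinates, and the $z_x$ are distinct within each cluster. The matrix $D$ is invertible, block diagonal with respect to the clusters, and satisfies
\begin{equation}\label{lang}
D=(1+A)D^{[-1]}.
\end{equation}
Here $A_{xy}=h_xe_yh_y/(z_x-z_y)^2$ if $x\ne y$ lie in the same cluster, and $A_{xy}=0$ otherwise. On $\CY$, put
\begin{equation}\label{Exi}
E=(D^{[-1]})^\tr\diag(e)D,\qquad \xi=D^{-1}h,\qquad c_{ij}=\sum_{x,y}E_{xy}\xi_x^{[i]}\xi_y^{[j]}.
\end{equation}
\end{definition}

The matrix $E$ is symmetric, and \eqref{lang} is \'etale over the space of matrices $A$. If $x$ is alone in its cluster, we always take $D_{xx}=1$, so that $E_{xx}=e_x$ and $\xi_x=h_x$.

\begin{proposition}\label{modes}
If {\rm(S)} has a proper solution on $\CY$ with $c_{10}\ne0$, then the same is true on $\CT$.
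\end{proposition}

\begin{proof}
Translate the $z_x$ in each cluster by $a/t$, using different constants $a$ for different clusters. In the limit $t=0$, the entries of $T$ joining different clusters vanish. So it suffices to treat the resulting block diagonal matrices $T$.

Put $e_x=y_x^{1+1/p}$, $d_x=y_x^{1/p-1}$ and $b_x=y_x^{1/p}h_x$. The maps from $(y,h)$ to $(e,h)$ and to $(d,b)$ are isogenies of tori, up to Frobenius, so they preserve properness. We have $\diag(y)\,T\diag(y)=\diag(e)(1+A)$. Hence $Y=\diag(y)D^{[-1]}$ satisfies
\[TY=Y^{[1]},\qquad Y^\tr TY=E,\qquad Y^{[1]}\xi=b.\]
It follows that $w_i=Y\xi^{[i]}$, so the two definitions of $c_{ij}$ agree.
\end{proof}

\section{Numerical data}\label{Sdata}

From now on, $\cd(\nu)\le3g-Cg^{5/6}$ with $C$ large. This forces $g$ to be large. All implied constants in this section are absolute, and nothing in it depends on $p$.

\subsection{Tracks and blocks}

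\begin{notation}
Put $m=\lceil g^{1/6}\rceil$ and $L=\lceil g^{2/3}\rceil$. Let $J$ be the least $j\ge1$ such that $j>r$ or $R_j\le L$. The rows $j<J$ are \emph{long} and the others are \emph{short}. Define
\[n_s=\begin{cases}R_s-L+r+2&\text{if }1\le s<J,\\ J+\#\{j\mid J\le j\le\min(r,s),\ R_j\ge s\}&\text{if }J\le s\le L.\end{cases}\]
Let $N$ be the largest odd integer with $(m+6)(N+1)+2J^2+2L\le n$. Let $N_0$ be the smaller of $N$ and the least odd integer $\ge(r_0+r+2)/m$. Put $n_0=mN_0+m-1$. We say that $\nu$ is \emph{saturated} if $N_0=N$.
\end{notation}

We have $r\le\sqrt{6g}$. Since $r_j>L-r$ for $1\le j<J$, we also have $J=O(g^{1/3})$. Therefore
\begin{equation}\label{count}
mN=g-O(g^{5/6}),\qquad \sum_{s=1}^Ln_s\le\cd(\nu)-r_0+O(g^{5/6}).
\end{equation}
In the second estimate, the terms $-L$ from $s<J$ cancel the terms $J$ from $s\ge J$, up to an excess of at most $L$. Note that $n_j\ge r+2$ for $0\le j<J$.

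Also $r_1\le0.9g$ if $r\ge1$. Otherwise $\nu(x_0)>1$ for some $x_0<0.1g+1$. Convexity then gives $\nu(x)\ge x/x_0$ for $x\ge x_0$, and so $\cd(\nu)>4g$.

We call $0,\dots,L$ \emph{tracks} and $0,\dots,N$ \emph{blocks}. Each block will be placed on some tracks. On each of these it receives an interval with integer endpoints, called its \emph{window}.

\begin{lemma}\label{schedule}
This can be done so that the following hold.
\begin{enumerate}
\item Block $0$ lies only on track $0$, with window $[1,m-1]$. Each block $\tau\ge1$ lies on three tracks $s_1<s_2<s_3$, with windows
\[[i_1,i_1+m],\qquad[i_2,i_2+m],\qquad[i_3,i_3+m-1].\]
\item We have $m\mid i_2$. If $s_1=0$, then $i_1=\tau m-1$. If $s_1>0$, then $m\mid i_1$ and $i_1\ne i_2$.
\item On each track, with the blocks taken in increasing order, every window begins where the previous one ends. The union of the windows is $[1,n_0]$ on track $0$, and contains $[-1,n_s]$ on track $s\ge1$.
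\end{enumerate}
\end{lemma}

\begin{proof}
For $s\ge1$, let $N_s$ be the least even integer with $(m-1)N_s\ge n_s+2m$. Then $N_s<N$, because $n_s\le0.9g+O(g^{1/2})$. By \eqref{count},
\[(m-1)\sum_{s=0}^LN_s\le\cd(\nu)+O(g^{5/6})\le3(m-1)N\]
if $C$ is large. Increase the $N_s$ with $s\ge1$, keeping them even and less than $N$, until $\sum_{s\geq 0}N_s=3N$.

We use McNaughton's wrap-around rule \cite{Mc}. Fill a $3\times N$ array, line by line, with $N_0$ copies of $0$, then $N_1$ copies of $1$, and so on. Since $N_s\le N$, the entries in column $\tau$ satisfy $s_1<s_2<s_3$. These are the tracks of block $\tau$.

The windows on track $0$ are now determined. On a track $s\ge1$, they are determined by the starting point. Choose it in $[-2m,-1]$ so that, modulo $2m$, we have $i_1\equiv\tau m$ for entries $s$ in the first line, and $i_2\equiv(\tau+1)m$ for entries $s$ in the second line. If $s$ appears in both lines, these conditions are compatible because $N_s$ is even and $N$ is odd. The last window ends at or after $-2m+(m-1)N_s\ge n_s$.
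\end{proof}

\subsection{The clusters}

There are three kinds of tails: \emph{receivers}, \emph{sources}, and \emph{twins}. Each source has a \emph{label} in $\{1,\dots,L\}$. The clusters are as follows.
\begin{enumerate}
\item[(a)] Each block $\tau\ge1$ gives a cluster with $m$ receivers and with one source for each of its non-zero tracks, labeled by that track. Block $0$ gives a cluster with $m-2$ receivers and two sources, labeled $1$ and $2$.
\item[(b)] Each pair $1\le s<s'<J$ gives a cluster of two sources, labeled $s$ and $s'$.
\item[(c)] There is a twin $(s)$ for each label $s$, and a twin $(uv)$ for each unordered pair of distinct sources $u,v$ in the same cluster. Each twin forms a cluster by itself.
\item[(d)] All other clusters consist of a single source, with every label used at least once.
\end{enumerate}
The definition of $N$ ensures that $n$ tails suffice.

\begin{notation}
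Let $U$ be the set of all sources and all twins $(uv)$. Put $n'=n-\#U$, which is $L$ plus the number of receivers. Define
\[\Lambda'=\{(i,j)\in\Lambda^+\mid i\le n'\}\setminus\{(0,0),(1,0)\}.\]
\end{notation}

If $\nu$ is not saturated, then $R_0<n_0\le n'$, and $\Lambda'$ indexes all the equations of (S). If $\nu$ is saturated, then $n'=n_0+L-1$ and every cluster has at most two sources. In that case the other equations of (S) are among the $c_{i0}$ with $n'<i\le n$, since $r_1\le0.9g$.

\section{The base case}\label{Sbase}

In this section, we solve the system to which (S) will degenerate.

\subsection{One block}

\begin{lemma}\label{block}
Let $i_1,i_2,i_3$ belong to a block $\tau\ge1$. Put $\iota=1$ if $s_1=0$, and $\iota=0$ otherwise. For $\eta,\phi,\psi\in(\FF^\times)^m$, put $\chi_k=\phi_k\eta_k^{\iota(p-1)}$. Consider the equations
\[\chi\cdot\eta^{[i]}=0,\qquad\phi\cdot\eta^{[i]}=0,\qquad\psi\cdot\eta^{[i]}=0,\]
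for $i$ in the interior of the first, second, and third window respectively. They have a proper solution at which the ratios $\psi_k/\phi_k$ are distinct, and each of the three expressions is non-zero at both endpoints of its window.
\end{lemma}

\begin{proof}
We restrict to independent $\eta$, and write $M=\eta^*$. By Lemma \ref{dual}, the last two sets of equations say that
\[\phi=aM^{[i_2]},\qquad\psi=a'M^{[i_3]}+a''M^{[i_3-1]}\]
for scalars $a,a',a''$. The first set then says that
\begin{equation}\label{tie}
\eta_k^{\iota(p-1)}M_k^{[i_2]-[i_1]}\ \text{ does not depend on }k.
\end{equation}
There are $3m-4$ equations in $3m$ unknowns. So, for properness, we need a solution $\eta$ of \eqref{tie} which is isolated in $\PP^{m-1}$.

The trace form of $\FF_{p^m}/\FF_p$ is symmetric, non-degenerate, and not alternating. So it has an orthogonal basis $\eta$, even when $p=2$ \cite{Al}. For this basis, $M_k=\eta_k/\operatorname{Tr}(\eta_k^2)$. Since $i_2\equiv0$ and $i_1\equiv-\iota$ modulo $m$, condition \eqref{tie} holds.

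To see that this solution is isolated, regard $(\eta,M)$ as a point of $\PP^{m-1}\times\PP^{m-1}$, with first coordinates normalized to $1$. Differentiate the equations $\sum_kM_k^{p^i}\eta_k=0$ for $0<i<m$. As $M$ is independent, this gives $d\eta=0$. Next raise \eqref{tie} to the power $p^{\max(i_1,i_2)}$, noting that $i_1>0$ if $\iota=1$. The result says that $M_k^{p^{|i_1-i_2|}-1}$ is the $p$-th power of a monomial in $\eta_k$. Since $i_1\ne i_2$, this gives $dM=0$. So the solution is isolated.

Choose $a,a',a''$ general. The coordinates of $\phi$ and $\psi$, and the values at the endpoints, are non-zero by Lemma \ref{dual}. If $\psi_k/\phi_k=\psi_l/\phi_l$ for all $a',a''$, then $(M_k/M_l)^{p-1}=1$, which forces $k=l$.
\end{proof}

\subsection{Joining the blocks}

Suppose that functions $\eta_k$ and $\theta_{ks}$ are given, for each receiver $k$ and each track $s$. The \emph{track equations} are
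\begin{equation}\label{track}
\sum_k\theta_{ks}\eta_k^{[i]}=0\qquad\text{for }s=0,\ 2\le i<n_0,\quad\text{and for }1\le s\le L,\ 0\le i<n_s.
\end{equation}
We always include with them the open condition $\sum_k\theta_{k0}\eta_k^{[1]}\ne0$.

\begin{definition}
\emph{System} (A) has non-zero unknowns $\eta_k,\phi_k,\psi_k$ for each receiver, with the $\psi_k/\phi_k$ distinct within each block, and non-zero unknowns $\kappa_0,\kappa_1$ for each block. Put $\theta_{k0}=\kappa_0\phi_k\eta_k^{p-1}$. For $s\ge1$, let $\theta_{ks}$ be $\psi_k$, $\phi_k$, or $\kappa_1\phi_k$ if $s$ is the largest, second largest, or third largest label in the cluster of $k$, and $0$ otherwise. The equations are \eqref{track}.
\end{definition}

\begin{proposition}\label{PA}
System {\rm(A)} has a proper solution.
\end{proposition}

\begin{proof}
We impose the equation for every $i$ in the interior of the union of the windows on track $s$. For $k$ in block $\tau$, rescale $\eta_k\mapsto t^\tau\eta_k$. By rescaling $\phi,\psi,\kappa_0,\kappa_1$, we can arrange that $\theta_{ks}\mapsto t^{\gamma(s,\tau)}\theta_{ks}$, with any exponents $\gamma(s,\tau)$. The terms of block $\tau$ in equation $(s,i)$ then carry the exponent $\gamma(s,\tau)+\tau[i]$.

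Choose $\gamma$ so that consecutive blocks on track $s$ have equal exponents at the common endpoint of their windows. The earlier block then has the smaller exponent to the left of that point, and the larger one to the right. For blocks not on track $s$, take $\gamma(s,\tau)$ very large.

In the limit system, an index inside a window involves only the block of that window. For $\tau\ge1$, these equations are solved properly by Lemma \ref{block}. For block $0$, take $\eta$ independent; the equations are then independent linear equations in $\phi$, and Lemma \ref{dual} applies. The values at the endpoints of all windows are non-zero. In particular, the open condition holds.

Each common endpoint of two windows gives one more equation, saying that the ratio of two such values is $-1$. On each track, the vector $(\theta_{ks})_k$ of each block can be scaled separately, without affecting the interior equations. This torus action is transitive on the set of possible tuples of ratios. So these last equations can be satisfied, and they cut the dimension by their number.
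\end{proof}

\section{Proof of the main theorem}\label{Sproof}

We pass from (A) to (S) through two intermediate systems.

\begin{notation}\label{unknowns}
Order the sources in each cluster by their labels. For $u,x$ in the same cluster, write $u\prec x$ if $u$ is a source and $x$ is a later source or a receiver. The letter $k$ denotes a receiver.

We use an unknown independent vector $\zeta=(\zeta_1,\dots,\zeta_L)$, and write $\zeta_u=\zeta_s$ if $u$ has label $s$. We also use the following non-zero unknowns in each cluster that contains sources:
\begin{itemize}
\item $\mu$, and $e_k$ for each receiver;
\item $h_x$ for each $x$ other than the first source;
\item $D_{uv}$ for sources $v\prec u$;
\item $\omega_{xu}$ for $u\prec x$. If $u$ is not the last source, then $\omega_{xu}=\omega_u$ does not depend on $x$. If $u$ is the last source, then the $\omega_{ku}$ are distinct.
\end{itemize}
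Put $D_{uu}=1$ and $\Omega_{xv}=\sum_{v\preceq u\prec x}\omega_{xu}D_{uv}^p$.

Let $G=\{(i,j)\mid1\le j\le i<J\}\cup\{(j,j)\mid J\le j\le r\}$. Let $\CZ$ be the space of symmetric $L\times L$ matrices supported on $G$ and its transpose. For $Z\in\CZ$, put $Z^{ij}=\sum_{s,s'}Z_{ss'}\zeta_s^{[i]}\zeta_{s'}^{[j]}$.
\end{notation}

\subsection{Separating the tracks}

\begin{definition}
\emph{System} (B) has the unknowns of Notation \ref{unknowns}. Its equations are
\[D_{uv}-D_{uv}^p=h_u\Omega_{uv}\quad(v\prec u),\qquad\sum_{v\preceq u}D_{uv}\zeta_v=0,\]
for each source $u$ which is not first, together with the track equations for
\begin{gather*}
D_{kv}=-(h_k\Omega_{kv})^{1/p},\qquad\eta_k=-\sum_vD_{kv}\zeta_v,\\
\theta_{k0}=\mu e_kh_k,\qquad\theta_{ks}=e_k\sum_vD_{kv}\zeta_v^{[s]}\quad(s\ge1).
\end{gather*}
\end{definition}

\begin{proposition}\label{PB}
System {\rm(B)} has a proper solution at which the linear map $\CZ\to\FF^G$, $Z\mapsto(Z^{ij})$, is bijective.
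\end{proposition}

\begin{proof}
Add the equations $\zeta_s=t^{p^{s+2}}$; these values are independent for general $t$. Put $W_s=t^{-(p^2-1)s}$, and $W_u=W_s$ if $u$ has label $s$. The exponent of $t$ in $W_s\zeta_s^{[i]}$ is strictly decreasing in $s$ for $s\le i$, and strictly increasing for $s\ge i$. Hence
\begin{equation}\label{sep}
W_s\zeta_s^{[i]}=W_i\zeta_i^{[i]}\cdot o(1)\qquad(s\ne i).
\end{equation}
Also the exponents in $\zeta_s$, $W_s\zeta_s$, and $W_s^p\zeta_s$ are strictly increasing for $s\ge1$.

In a cluster with first source $a$, rescale
\begin{gather*}
\omega_{xu}\mapsto W_u^p\omega_{xu},\qquad h_u\mapsto\frac{\zeta_u}{W_a^p\zeta_a}h_u,\qquad D_{uv}\mapsto\frac{\zeta_u}{\zeta_v}\cdot\frac{W_v^p\zeta_v}{W_a^p\zeta_a}D_{uv}\quad(v\prec u),\\
h_k\mapsto(W_a\zeta_a)^{-p}h_k,\qquad e_k\mapsto W_a\zeta_ae_k,\qquad\mu\mapsto(W_a\zeta_a)^{p-1}\mu.
\end{gather*}
Then $\Omega_{xv}$ becomes $W_v^p(\omega_{xv}+o(1))$, because $W_u\zeta_u/(W_v\zeta_v)=o(1)$ for $v\prec u$. The equations for a source $u$ have limits $D_{uv}=h_u\omega_v$ and $D_{ua}+1=0$. They determine non-zero values of $h_u$ and of the $D_{uv}$.

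In the limit, $\eta_k=(h_k\omega_a)^{1/p}$ and $\theta_{k0}=\mu e_kh_k$. By \eqref{sep}, for $s\ge1$ the limit of $\theta_{ks}/(W_s\zeta_s^{[s]})$ is $-e_k(h_k\omega_{kv})^{1/p}$ if the cluster has a source $v$ with label $s$, and is $0$ otherwise. After an invertible monomial change of unknowns, and apart from unknowns that appear in no equation, this is system (A). So Proposition \ref{PA} applies.

Finally, rescale $Z_{ss'}\mapsto W_sW_{s'}Z_{ss'}$ and divide $Z^{ij}$ by $W_i\zeta_i^{[i]}W_j\zeta_j^{[j]}$. By \eqref{sep}, the map $\CZ\to\FF^G$ then tends to the identity.
\end{proof}

\subsection{From tracks to rows}

\begin{definition}
\emph{System} (C) has the unknowns of Notation \ref{unknowns}, together with $Z\in\CZ$ and $D_{kv}$ for $v\prec k$. Put
\begin{gather*}
\eta_k=\mu h_k-\sum_vD_{kv}\zeta_v,\qquad P_{ij}=\sum_{v\prec k}e_kD_{kv}\zeta_v^{[i]}\eta_k^{[j]},\\
c'_{ij}=Z^{ij}+P_{ij}+P_{ji}+\sum_ke_k\eta_k^{[i]+[j]}.
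\end{gather*}
The equations are $c'_{ij}=0$ for $(i,j)\in\Lambda'$, and
\begin{equation}\label{tower}
D_{xv}-D_{xv}^p=h_x\Omega_{xv}\quad(v\prec x),\qquad\sum_{v\preceq u}D_{uv}\zeta_v=\mu h_u\quad(u\text{ a source, not first}).
\end{equation}
\end{definition}

\begin{proposition}\label{PC}
System {\rm(C)} has a proper solution with $c'_{10}\ne0$ such that, in each cluster with exactly two sources $v\prec u$, the pair $\big(\mu h_u,\ D_{uv}(\zeta_u+\zeta_v)\big)$ is independent.
\end{proposition}

\begin{proof}
Let $B_{sj}$ be the sum of $e_kD_{kv}\eta_k^{[j]}$ over the pairs $v\prec k$ in which $v$ has label $s$. Then $P_{ij}=\sum_sB_{sj}\zeta_s^{[i]}$, and
\begin{equation}\label{row}
c'_{ij}=\sum_s\beta_{sj}\zeta_s^{[i]}+\sum_k\alpha_{kj}\eta_k^{[i]},
\end{equation}
where
\[\beta_{sj}=B_{sj}+\sum_{s'}Z_{ss'}\zeta_{s'}^{[j]},\qquad\alpha_{kj}=e_k\Big(\eta_k^{[j]}+\sum_vD_{kv}\zeta_v^{[j]}\Big).\]
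Note that $\alpha_{k0}=\mu e_kh_k$. Rescale
\[\mu\mapsto t^p\mu,\quad h_k\mapsto t^{-p}h_k,\quad e_k\mapsto te_k,\quad D_{kv}\mapsto t^{-1}D_{kv},\quad Z\mapsto t^{-[r+1]}Z.\]
The limit of \eqref{tower} consists of the equations for the sources in (B) and the formula for $D_{kv}$ in (B). The limits of $t\eta_k$, of $t^{-1}\alpha_{k0}$, and of $\alpha_{kj}$ for $j\ge1$ are the functions $\eta_k$, $\theta_{k0}$, and $\theta_{kj}$ of (B). So, for $s\geq 1$, the limit of $t^{[i]}P_{si}$ is the left side of track equation $(s,i)$. We treat the remaining equations in four groups.

\smallskip
\emph{Auxiliary equations.} Let $\epsilon_0=1$, and $\epsilon_j=0$ for $j\ge1$. For $0\le j<J$ and $1\le s\le L$, add an unknown $X_{sj}$ and the equation
\begin{equation}\label{aux}
\beta_{sj}=t^{\epsilon_j-[n_j]}X_{sj}.
\end{equation}
Since $j\le r$ and $n_j\ge r+2$, its limit says that $t^{[j]}B_{sj}$ vanishes at $t=0$. As $\zeta$ is independent, these limits are equivalent to the track equations $(s,j)$ with $1\le s\le L$ and $0\le j<J$.

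\smallskip
\emph{Long rows.} For $0\le j<J$, impose $c'_{ij}=0$ for all $i<n_j+L$, starting from $i=2$ if $j=0$, and from $i=J$ if $j\ge1$. This includes all pairs of $\Lambda'\setminus G$ in row $j$. Substitute \eqref{aux} in \eqref{row}. The two sums then carry the exponents $\epsilon_j-[n_j]$ and $\epsilon_j-[i]$.

For $i<n_j$, the limit is therefore track equation $(j,i)$. The same computation for $(i,j)=(1,0)$ turns the open condition in (B) into $c'_{10}\ne0$. For the $L$ values $i\ge n_j$, the limit is $\sum_sX_{sj}\zeta_s^{[i]}$ plus a term not involving $X$. These equations determine the $X_{sj}$.

\smallskip
\emph{Short rows.} Let $J\le j\le r$. For $j<i\le R_j$, the limit of $t^{[j]}c'_{ij}=0$ is track equation $(i,j)$. We add the equation $P_{jj}=0$, whose limit is track equation $(j,j)$.

\smallskip
\emph{The pairs in $G$.} Here $i,j\ge1$, so $\sum_ke_k\eta_k^{[i]+[j]}$ carries the exponent $1-[i]-[j]\ge0$. If $i=j\ge J$, we have imposed $P_{jj}=0$. If $i,j<J$, we use \eqref{aux} and the identity
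\[Z^{ij}+P_{ij}+P_{ji}=\sum_s\beta_{sj}\zeta_s^{[i]}+\sum_s\beta_{si}\zeta_s^{[j]}-Z^{ij}.\]
In both cases the limit of $t^{[r+1]}c'_{ij}$ is $\pm Z^{ij}$. Near the solution from Proposition \ref{PB}, these equations determine $Z$.

\smallskip
By the definition of $n_s$, every track equation has now appeared exactly once. So eliminating $D_{kv}$, $X$, and $Z$ from the limit system leaves (B), and Proposition \ref{PB} applies. The last assertion holds because $\mu h_u$ becomes $t^p$ times a non-zero function, while $D_{uv}(\zeta_u+\zeta_v)$ is non-zero in the limit.
\end{proof}

\subsection{Solving system (S)}\label{Sfinal}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{criterion} and \ref{modes}, it suffices to find a proper solution of (S) on $\CY$ with $c_{10}\ne0$. We pass to two limits in succession. Put
\[\alpha=E\xi,\qquad\text{so that}\qquad\alpha_u=\sum_xD_{xu}^pe_xh_x.\]

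\emph{First limit: the receivers.} Rescale $e_k\mapsto te_k$ for all receivers. At $t=0$, the columns of $A$ indexed by receivers vanish. We work on the sheet of the \'etale covering \eqref{lang} on which the corresponding columns of $D$ are congruent modulo $t$ to those of the identity matrix. For a source $u\prec k$ and receivers $k\ne l$, formula \eqref{Exi} gives
\begin{equation}\label{Ek}
E_{ku}\equiv te_kD_{ku},\qquad E_{kk}\equiv te_k,\qquad E_{kl}\equiv0\pmod{t^2}.
\end{equation}

Let $\zeta_s=\xi_{(s)}$. Define $\lambda_x\in\FF_p^L$ to be the $s$-th unit vector if $x$ is the twin $(s)$ or a source with label $s$, and put $\lambda_{(uv)}=\lambda_u+\lambda_v$. Add an unknown $Z\in\CZ$ and one equation for each twin, as follows. If $u,v$ form a cluster of type (b) with labels $s,s'$, impose $e_{(uv)}+E_{uv}=tZ_{ss'}$. For the other twins $(uv)$, impose $e_{(uv)}+E_{uv}=0$. For the twin $(s)$, impose
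\[e_{(s)}+\sum_{u\text{ of label }s}\Big(E_{uu}+\sum_{v\ne u}e_{(uv)}\Big)=tZ_{ss}.\]
These equations determine $e_x$ for every twin $x$. Summing over sources and twins, they imply
\begin{equation}\label{cancel}
\sum_{x,y}E_{xy}\lambda_x\lambda_y^\tr=tZ.
\end{equation}

Next, with $Q=p^{n'+1}$, add the equations
\begin{equation}\label{excite}
\xi_u=\lambda_u\cdot\zeta+t^Q\rho_u\qquad(u\in U).
\end{equation}
Here the $\rho_u$ are new unknowns if $\nu$ is saturated, and are $0$ otherwise. Substitute \eqref{Ek}, \eqref{cancel}, and \eqref{excite} in \eqref{Exi}. The terms of $c_{ij}$ not involving $\rho$ add up to $t(c'_{ij}+o(1))$, where $c'_{ij}$ is given by the formula in (C) with $\mu=1$. For $i\ge j$, the terms involving $\rho$ are divisible by $t^{Q[i]}$.

If $(i,j)\in\Lambda'$, then $Q[i]>1$, so the limit of $c_{ij}=0$ is $c'_{ij}=0$. If $\nu$ is saturated, we also impose $c_{i0}=0$ for $n'<i\le n$. For these $i$ we have $Q[i]\le1$, and the limit equation is
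\[\sum_{u\in U}\alpha_u\rho_u^{[i]}+(\text{a term not involving }\rho)=0.\]
After raising to the power $p^i$, these are $\#U$ linear equations in $\rho$ with matrix $(\alpha_u^{p^i})$. They determine $\rho$ if $(\alpha_u)_{u\in U}$ is independent.

Eliminate $\rho$, the $h_{(uv)}$, and the $e_x$ for twins $x$. What remains of the limit system is
\begin{equation}\label{Sprime}
\xi_u=\zeta_u\quad(u\text{ a source}),\qquad c'_{ij}=0\quad((i,j)\in\Lambda').
\end{equation}
We need a proper solution of \eqref{Sprime} such that
\begin{enumerate}
\item[(i)] $\zeta$ is independent and $c'_{10}\ne0$;
\item[(ii)] the resulting value of $e_x$ is non-zero for every twin $x$;
\item[(iii)] $(\alpha_u)_{u\in U}$ is independent, if $\nu$ is saturated.
\end{enumerate}

\emph{Second limit: the sources.} Give the sources distinct positive integers $a_u$, increasing within each cluster, with the smallest ones going to the clusters of type (d). With a new parameter $t$, rescale
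\[e_u\mapsto t^{2a_u}\bar e_u,\qquad z_u\mapsto t^{a_u}\bar z_u,\qquad z_k\mapsto t^{a_q}\bar z_k,\]
where $q$ is the last source in the cluster of $k$. For sources $v\prec u$, the limit of $A_{vu}$ is $0$. For $u\prec x$, the limit of $A_{xu}$ is $h_x\omega_{xu}$, where
\[\omega_{xu}=\bar e_uh_u/\bar z_u^2\quad(u\text{ not last}),\qquad\omega_{kq}=\bar e_qh_q/(\bar z_k-\bar z_q)^2.\]
Given $h$, $\bar e$, and $\bar z_q$, every value of $\omega$ allowed in Notation \ref{unknowns} arises from a finite non-empty set of $\bar z$. The corresponding points $z_x$ are distinct for general $t$.

Take the sheet on which $D$ is unitriangular at $t=0$. Then \eqref{lang} and the equations $\xi_u=\zeta_u$ become \eqref{tower} with $\mu=1$, together with $h_u=\zeta_u$ for each first source. System (C) is invariant under $(\mu,h,\omega)\mapsto(\mu/c,ch,\omega/c)$ in each cluster, so the condition $\mu=1$ is harmless. Proposition \ref{PC} therefore gives a proper solution of the limit system, and (i) holds.

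To check (ii) and (iii), let $v\prec u$ be sources. By \eqref{lang} and the symmetry $e_vA_{vx}=e_xA_{xv}$,
\[e_vD_{vu}=e_vD_{vu}^p+\sum_xA_{xv}\,e_xD_{xu}^p,\]
where $x$ runs over the sources. The terms with $x\succeq u$ are divisible by $e_u$, and $D_{xu}=o(1)$ for $x\prec u$. By Nakayama's lemma, $e_u$ divides $e_vD_{vu}$ for all $v\prec u$. Consequently
\[E_{uv}=t^{2a_u}\bar e_u\big(D_{uv}+o(1)\big)\quad(v\preceq u),\qquad\alpha_u=t^{2a_u}\bar e_u\big(h_u+o(1)\big).\]
Thus $e_{(uv)}=-E_{uv}$ is non-zero. In $e_{(s)}$, the lowest power of $t$ comes from a single cluster of type (d). This proves (ii).

Suppose that $\nu$ is saturated, so that each cluster has at most two sources. For $v\prec u$, we have $\alpha_{(uv)}=-E_{uv}(\zeta_u+\zeta_v)$. So the members of $(\alpha_x)_{x\in U}$ of order $t^{2a_u}$ are $\alpha_u$ and, if $u$ is a second source, $\alpha_{(uv)}$. Their leading coefficients are independent, by Proposition \ref{PC}. Hence every non-trivial $\FF_p$-linear combination of the $\alpha_x$ with $x\in U$ has a non-zero leading coefficient. This proves (iii), and the theorem.
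\end{proof}

\section{Applications}\label{Sapp}

\begin{proof}[Proof of Application \ref{app1}]
The sum of the $g$ smallest slopes is $\nu(g)$. If $\nu(g)\le4$, then $\nu(x)\le4x/g$ on $[0,g]$ by convexity. Hence
\[\cd(\nu)\le\sum_{j=0}^3\Big(g-\frac{jg}4+1\Big)=\frac{5g}2+4,\]
and Theorem \ref{main} applies for large $g$. For $\nu=(d/g,(g-d)/g)$, we have $\nu(g)=d$ and
\[\cd(\nu)=\sum_{x=1}^g\lceil dx/g\rceil=\frac{(d+1)(g-1)}2+d.\]
So $\cd(\nu)\le3g-3$ forces $d\le4$.
\end{proof}

\begin{proof}[Proof of Application \ref{app2}]
Adding slopes $0$ and $1$ does not change $\cd(\nu)$. If $C'$ is large and $e\ge C'g^{5/6}$, then
\[C(g+e)^{5/6}\le C(g^{5/6}+e^{5/6})\le3e.\]
So $\nu\oplus(0,1)^e$ satisfies the bound of Theorem \ref{main} in genus $g+e$. The statement about Conjecture \ref{oort} is Theorem \ref{main} applied to $\nu_1\oplus\nu_2$.
\end{proof}

\end{document}
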